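\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sf}{\mathbb{S}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\D}{\mathcal{D}}
\def\<{\langle}
\def\>{\rangle}
\def\proof{\noindent{\it Proof: }}
\def\qed{\hfill$\square$\vspace{1.5ex}}

\begin{document}

\title{Universality and undecidability of isometric deformations in low codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Two questions lie behind much of the work on isometric immersions $f\colon M^n\to\R^{n+p}$ whose codimension is small with respect to $n$. The first is to tell which of them are rigid, that is, congruent to every other isometric immersion of $M^n$ into $\R^{n+p}$. The second is to determine the \emph{deformation space} $\D_p(M)$ formed by the congruence classes of all these immersions.

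Rigidity follows from several open conditions on the second fundamental form; see \cite{all}, \cite{bbg} and \cite{cd}. Such criteria leave out the exceptional submanifolds, which are well understood in codimension one. Sbrana \cite{sb} and Cartan \cite{ca} found that a deformable hypersurface that is neither flat, ruled nor surface-like has either a single deformation or a one-parameter family of them. Sacksteder \cite{sa} showed that a deformation of a compact hypersurface of dimension $n\ge3$ can only change the sign of the second fundamental form on some components of the complement of the set of totally geodesic points.

In codimension two, the compact case with $n\geq5$ was treated by Dajczer and Gromoll \cite{dg}. Dajczer and Morais \cite{dm} proved the rigidity of the parabolic submanifolds of rank two that are nowhere ruled or surface-like, and Florit and Freitas \cite{ff} described the deformations in rank two. In higher codimension, the theory of genuine deformations of Dajczer and Florit \cite{df}, extended by Florit and Guimar\~aes \cite{fg}, reduces the problem to ruled submanifolds. It does not say which deformation spaces occur, and one may hope for a description like that of Sbrana and Cartan in each codimension.

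We prove here that there is no effective description of this kind. Let $X\subset\R^s$ be any real algebraic set. For all large $p$ and all $n\ge4p$, we construct a compact real analytic Riemannian manifold $M^n$ whose \emph{local} isometric immersions into $\R^{n+p}$ are parametrized by the real points of $X$, and whose \emph{global} ones are parametrized by the integer points of $X$. We also obtain $X$ as the deformation space of a metric on the sphere $\Sf^n$ arbitrarily close to the round one. In particular, every closed manifold is such a deformation space.

Combined with the solution of Hilbert's tenth problem, this shows that rigidity is undecidable. For all sufficiently large fixed $p$ and each fixed $n\ge4p$, no algorithm can tell whether a compact submanifold $M^n\subset\R^{n+p}$ given by polynomials is rigid. Nor can an algorithm tell whether a metric given by polynomials admits an isometric immersion into $\R^{n+p}$. Both statements hold for one fixed diffeomorphism type. The codimension that we need is large, and we do not know its least possible value. In the last section we show that for compact $C^\infty$ submanifolds a weaker form of universality appears already in codimension two.

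Our examples are hypersurfaces of multirotational submanifolds, in the sense of the warped product representations of N\"olker \cite{no}. The main point is to show that they have no isometric immersions besides the evident ones. For this we use arguments of Moore \cite{mo} and Otsuki \cite{ot}. We then use the idea, central in \cite{dm}, that the splitting tensor of the nullity dictates the form of the second fundamental form of any deformation. This leads to the problem of lowering the rank of a matrix by changing its diagonal, whose computational hardness was studied in \cite{tvz}. The models for our universality statement are the theorems of Mn\"ev \cite{mn} on point configurations and of Kapovich and Millson \cite{km} on linkages. Undecidability results for immersions without a prescribed metric are due to Manin and Weinberger \cite{mw}; there the difficulty lies in the topology of the manifold.

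\section{Preliminaries}

Manifolds are connected and nonempty, and maps are of class $C^\infty$. We give the set of isometric immersions of $M^n$ into $\R^{n+p}$ the compact-open $C^\infty$ topology. Its quotient by the isometry group of $\R^{n+p}$ is $\D_p(M)$.

Let $\alpha\colon V\times V\to L$ be a symmetric bilinear map between finite dimensional real vector spaces, where $L$ is Euclidean. We write
$$
R_\alpha(X,Y,Z,W)=\<\alpha(X,W),\alpha(Y,Z)\>-\<\alpha(X,Z),\alpha(Y,W)\>.
$$
If $\alpha$ is the second fundamental form of a Euclidean submanifold, then $R_\alpha$ is its curvature tensor. The first of the three facts below adapts the regular element argument of \cite{mo}.

\begin{proposition}\label{moore}
Let $A$ be a real symmetric bilinear form on $V$ that is definite on a subspace $V_0$ with $\dim V_0>\dim L+1$. Suppose that $R_\alpha=R_A$ whenever one of the arguments lies in $V_0$. Then there is a unit vector $\xi\in L$ such that $\<\alpha,\xi\>=A$.
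\end{proposition}

\proof Put $\beta=(\alpha,A)$, with values in $L\oplus\R$ endowed with the Lorentzian product $(u,a)\cdot(u',a')=\<u,u'\>-aa'$. By assumption,
\begin{equation}\label{flat}
\beta(Y,Z)\cdot\beta(Z',Z'')=\beta(Y,Z')\cdot\beta(Z,Z'')\quad\mbox{for } Y\in V_0.
\end{equation}
Choose $X_0\in V$ for which $\beta(V_0,X_0)$ has the largest possible dimension, and then $0\ne Y_0\in V_0$ with $\beta(Y_0,X_0)=0$. For any $Z\in V$ we have $\beta(Y_0,Z)\in\beta(V_0,X_0)$, since otherwise $\beta(V_0,X_0+tZ)$ would have larger dimension for small $t\neq0$. On the other hand, $\beta(Y_0,Z)$ is orthogonal to $\beta(V_0,X_0)$ by (\ref{flat}). Hence
$$
\beta(Y_0,Y_0)\cdot\beta(Z,Z')=\beta(Y_0,Z)\cdot\beta(Y_0,Z')=0
$$
for all $Z,Z'\in V$. Thus $\xi=\alpha(Y_0,Y_0)/A(Y_0,Y_0)$ satisfies $\<\alpha,\xi\>=A$. Evaluating this at $(Y_0,Y_0)$ gives $\|\xi\|=1$.\qed

The second fact deals with the case of equality in the lemma of \cite{ot}.

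\begin{proposition}\label{otsuki}
Let $\gamma\colon V\times V\to L$ be symmetric and bilinear. Let $E\subset V$ be a subspace of dimension $p>\dim L$ such that $R_\gamma(X,Y,Y,X)<0$ for all linearly independent $X,Y\in E$. Then $\dim L=p-1$. Moreover, any linear map $\sigma\colon V\to L$ satisfying
\begin{equation}\label{sig}
\<\sigma X,\gamma(Y,Z)\>=\<\sigma Y,\gamma(X,Z)\>\quad\mbox{for all } X,Y,Z\in V
\end{equation}
vanishes.
\end{proposition}

\proof Fewer than $p$ quadratic forms on $E\otimes\mathbb{C}$ have a common nontrivial zero $X+iY$. Hence $\gamma(X,X)=\gamma(Y,Y)$ and $\gamma(X,Y)=0$, so that $\|\gamma(X,X)\|^2=R_\gamma(X,Y,Y,X)\le0$. Therefore there is $0\neq X_0\in E$ with $\gamma(X_0,X_0)=0$. If $Z\in E$ is not a multiple of $X_0$, then
$$
\|\gamma(X_0,Z)\|^2=-R_\gamma(X_0,Z,Z,X_0)>0.
$$
It follows that $\dim L=p-1$ and $\gamma(X_0,E)=L$. Taking $Y=Z=X_0$ in (\ref{sig}) gives $\sigma X_0=0$. Taking only $Y=X_0$ then gives $\sigma=0$.\qed

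The third fact is classical.

\begin{proposition}\label{obtuse}
Suppose that $v_1,\ldots,v_p\in\R^{p-1}$ have pairwise negative inner products. Then the coefficients of any nontrivial linear relation among them are all nonzero and have the same sign. In particular, any $p-1$ of these vectors form a basis.
\end{proposition}

\proof Write the relation as $\sum_{i\in I}a_iv_i=\sum_{j\in J}a_jv_j$, with positive coefficients, $I\cap J=\emptyset$ and $I\neq\emptyset$. If $J\ne\emptyset$, the inner product of the two sides is negative, which is absurd. Hence $\sum_{i\in I}a_iv_i=0$. Pairing with a vector whose index is not in $I$ would again give a negative number.\qed

\section{Multirotational submanifolds}

Fix integers $2\le p<m$. We call a real symmetric $m\times m$ matrix $P$ \emph{admissible} if it is positive definite and $P_{ij}>0$ for all $i,j\le p$. Let $K(P)$ be the set of points $k\in(0,\infty)^m$ for which there are vectors $v_1,\ldots,v_m\in\R^{p-1}$ with
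\begin{equation}\label{gram}
\<v_i,v_j\>=k_i^2\delta_{ij}-P_{ij}.
\end{equation}
Proposition \ref{obtuse} applies to $v_1,\ldots,v_p$. Thus the $v_j$ with $j\ne i$ span $\R^{p-1}$ for every $i$, and $v_i$ is determined by its inner products with them. Consequently,
\begin{equation}\label{one}
\mbox{two distinct points of $K(P)$ differ in at least two coordinates.}
\end{equation}
Applying the Gram--Schmidt process to $v_1,\ldots,v_{p-1}$, we may take all the $v_i$ to depend continuously on $k$.

Take $d\ge\max\{m,p+3\}$ and set $n=d+m-1$. Choose $e_1,\ldots,e_m\in\R^d$ with $\<e_i,e_j\>=P_{ij}$; these vectors are linearly independent. Put $r_i(z)=1+\<e_i,z\>$ and consider
$$
N^{n+1}=\{(z,\theta)\in\R^d\times\R^m : r_i(z)>0\mbox{ for all } i\},\qquad
g=\|dz\|^2+\sum_ir_i^2\,d\theta_i^2 .
$$
Let $\Gamma$ be the distribution tangent to the factor $\R^d$. We regard each $T\in\R^d$ as a constant section of $\Gamma$, and we put $E_i=r_i^{-1}\partial/\partial\theta_i$. The Levi-Civita connection is given by
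\begin{equation}\label{conn}
\nabla T=\sum_i\<e_i,T\>E_i\,d\theta_i,\qquad \nabla E_i=-e_i\,d\theta_i.
\end{equation}
Hence the curvature tensor $R^N$ vanishes whenever one of its arguments lies in $\Gamma$, and
\begin{equation}\label{curv}
R^N(X,Y,Y,X)=-\sum_{i<j}P_{ij}r_ir_j\,\big((d\theta_i\wedge d\theta_j)(X,Y)\big)^2.
\end{equation}

Each $k\in K(P)$ gives an isometric immersion of $N^{n+1}$ into
$$
\R^{n+p}=\R^d\oplus\R^{p-1}\oplus\R^m
$$
as follows. By (\ref{gram}), the vectors $\bar w_i=e_i+v_i$ are mutually orthogonal and $\|\bar w_i\|=k_i$. Let $\bar\eta_1,\ldots,\bar\eta_m$ be the standard basis of $\R^m$. Let $\Phi_\theta$ be the orthogonal map that fixes the orthogonal complement of these $2m$ vectors and takes $\bar w_i$ and $\bar\eta_i$ to
$$
w_i=\cos(k_i\theta_i)\bar w_i+k_i\sin(k_i\theta_i)\bar\eta_i,\qquad
\eta_i=\cos(k_i\theta_i)\bar\eta_i-k_i^{-1}\sin(k_i\theta_i)\bar w_i.
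$$
Its restriction $\Lambda$ to $\R^d$ is $\Lambda T=T+\sum_ik_i^{-2}\<e_i,T\>(w_i-\bar w_i)$. Define
$$
f_k(z,\theta)=z+\sum_ik_i^{-2}r_i(z)(w_i-\bar w_i).
$$
For $f=f_k$ we have
\begin{equation}\label{system}
\begin{array}{ll}
df=\Lambda\,dz+\sum_ir_i\eta_i\,d\theta_i,\qquad & d(\Lambda T)=\sum_i\<e_i,T\>\eta_i\,d\theta_i,\\[1ex]
d\eta_i=-w_i\,d\theta_i, & dw_i=k_i^2\eta_i\,d\theta_i,
\end{array}
\end{equation}
as well as
\begin{equation}\label{prod}
\begin{array}{lll}
\<\Lambda T,\Lambda T'\>=\<T,T'\>,\quad&\<\Lambda T,w_i\>=\<T,e_i\>,\quad&\<w_i,w_j\>=k_i^2\delta_{ij},\\[1ex]
\<\eta_i,\eta_j\>=\delta_{ij},&\<\eta_i,\Lambda T\>=0,&\<\eta_i,w_j\>=0.
\end{array}
\end{equation}
Therefore $f_k$ is an isometric immersion. Its second fundamental form is $-\sum_ir_i\Phi_\theta(v_i)\,d\theta_i^2$.

The component of $f_k$ in the plane spanned by $\bar w_i,\bar\eta_i$ is $k_i^{-2}(r_iw_i-\bar w_i)$. This has two consequences. First, $f_k$ is $2\pi$-periodic in $\theta_i$ if and only if $k_i$ is an integer. Second, the point $f_k(z,\theta)$ determines each $r_i$, each $k_i\theta_i$ modulo $2\pi$, and hence $z$.

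We now pass to a compact hypersurface. Fix $0\le l<m$ and $0<\rho<1$ with $\rho\|e_i\|<1$ for all $i$. Let $\tilde M^n\subset N^{n+1}$ be given by
\begin{equation}\label{hyp}
\|z\|^2+\sum_{i>l}2(1-\cos\theta_i)=\rho^2,\qquad |\theta_i|<\pi\mbox{ for } i>l.
\end{equation}
Let $M^n$ be its quotient by the translations by multiples of $2\pi$ in $\theta_1,\ldots,\theta_l$, with the metric induced by $g$. Since $2(1-\cos\theta_i)=(2\sin(\theta_i/2))^2$, the manifold $M^n$ is analytically diffeomorphic to $\Sf^{n-l}\times\Tor^l$.

\begin{proposition}\label{class}
Let $f\colon U\to\R^{n+q}$, $q\le p$, be an isometric immersion of a connected open subset $U\subset\tilde M^n$. Then $q=p$ and $f$ is congruent to $f_k|_U$ for a unique $k\in K(P)$. The resulting bijection between $K(P)$ and $\D_p(U)$ is a homeomorphism.
\end{proposition}

\proof The points of $\tilde M^n$ with $z=0$ form a submanifold of codimension $d\geq2$. Hence $U'=U\cap\{z\ne0\}$ is connected and dense in $U$. Along $U'$ the distribution $\Gamma$ is transversal to $\tilde M^n$. Thus $\Gamma'=\Gamma\cap TU'$ has rank $d-1$, and there are tangent vector fields $X_1,\ldots,X_m$ on $U'$ with $d\theta_j(X_i)=\delta_{ij}$.

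Let $\nu$ be a unit normal field of $\tilde M^n$ in $N^{n+1}$, and let $A$ be the corresponding real valued second fundamental form. The leaves of $\Gamma$ are totally geodesic and meet $\tilde M^n$ in round spheres. So $A$ is definite on $\Gamma'$. If $\alpha$ is the second fundamental form of $f$, the two Gauss equations give
\begin{equation}\label{gauss}
R_\alpha-R_A=R^N\quad\mbox{on } TU'.
\end{equation}

\noindent\emph{Step 1.} Since $d-1>q+1$, Proposition \ref{moore} with $V_0=\Gamma'$ provides at each point of $U'$ a unit normal vector $\xi$ of $f$ with $\<\alpha,\xi\>=A$. Let $L$ be the orthogonal complement of $\xi$ in the normal space. Then $\gamma=\alpha-A\xi$ takes values in $L$, and $R_\gamma=R^N$ by (\ref{gauss}).

Since $P$ is admissible, (\ref{curv}) shows that Proposition \ref{otsuki} applies to $\gamma$ with $E$ spanned by $X_1,\ldots,X_p$. Hence $q=p$. For $Y\in\Gamma'$, the map $\sigma=\gamma(\,\cdot\,,Y)$ satisfies (\ref{sig}) and therefore vanishes. Thus $\alpha(Y,Y)=A(Y,Y)\xi$ for $Y\in\Gamma'$, which shows that $\xi$ and $L$ are smooth.

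\vspace{1ex}\noindent\emph{Step 2.} Define a fiberwise isometric map $\iota\colon TN|_{U'}\to\R^{n+p}$ by $\iota X=f_*X$ for $X\in TU'$ and $\iota\nu=\xi$. Its image is $L^\perp$. Since $\<\alpha,\xi\>=A$, the Gauss and Weingarten formulas give
$$
X(\iota W)=\iota\nabla_XW+\psi(X,W)
$$
for any section $W$ of $TN|_{U'}$. Here $\psi$ is a tensor with values in $L$ that restricts to $\gamma$ on $TU'\times TU'$. The Gauss equation for the subbundle $L^\perp$ of the trivial bundle reads
$$
R^N(X,Y,W,W')=\<\psi(X,W'),\psi(Y,W)\>-\<\psi(X,W),\psi(Y,W')\>.
$$
Take $W=T\in\Gamma$ and $W'\in TU'$. Then $\sigma=\psi(\,\cdot\,,T)$ satisfies (\ref{sig}), and so $\psi(\,\cdot\,,T)=0$ for all $T\in\Gamma$.

\vspace{1ex}\noindent\emph{Step 3.} Put $\Lambda T=\iota T$ and $\eta_i=\iota E_i$. The first equation in (\ref{system}) holds by definition, and the second holds by (\ref{conn}) and Step 2. As the $e_i$ are linearly independent, the exterior derivative of the second equation gives $d\eta_i\wedge d\theta_i=0$ for every $i$. Hence there are maps $w_i,u_i\colon U'\to\R^{n+p}$ such that
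$$
d\eta_i=-w_i\,d\theta_i,\qquad dw_i=u_i\,d\theta_i,
$$
where the second equation comes from differentiating the first.

By (\ref{conn}) we have $w_i=\Lambda e_i+v_i$ with $v_i\in L$. In particular $\<w_i,\eta_j\>=0$. Differentiating this along $X_j$, $j\neq i$, gives $\<w_i,w_j\>=0$. So the functions $k_i=\|w_i\|$ satisfy (\ref{gram}) and (\ref{prod}) at each point. As $L$ has rank $p-1$, the map $k=(k_1,\ldots,k_m)$ takes values in $K(P)$.

We have $dk_j\wedge d\theta_j=0$ for all $j$. Thus only $k_i$ can vary along an integral curve of $X_i$, and by (\ref{one}) it does not. Hence $X_i(k_i)=0$, and therefore $dk_i=0$. So $k$ is constant on $U'$.

Differentiating along $X_i$ the identities in (\ref{prod}) that involve $w_i$, we obtain
$$
\<u_i,\Lambda T\>=0,\qquad\<u_i,w_j\>=0,\qquad\<u_i,\eta_j\>=k_i^2\delta_{ij}.
$$
The vectors $\Lambda T,w_j,\eta_j$ span $\R^{n+p}$, because the $v_j$ span $L$. Hence $u_i=k_i^2\eta_i$, and all of (\ref{system}) holds.

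\vspace{1ex}\noindent\emph{Step 4.} By (\ref{prod}), after a rigid motion the data $(f,\Lambda,\eta_i,w_i)$ agree at one point of $U'$ with the corresponding data of $f_k$. Both solve the linear system (\ref{system}), so they agree along every curve in $U'$ starting at that point. Thus $f=f_k$ on $U'$, and by continuity on $U$.

Finally, the second fundamental form $\alpha_k$ of $f_k|_U$ satisfies
$$
\|\alpha_k(X_i,X_i)\|^2=A(X_i,X_i)^2+r_i^2(k_i^2-P_{ii})
$$
at any point of $U'$. Hence $k$ is determined by the congruence class of $f_k|_U$ and depends continuously on it. Conversely, $f_k$ depends continuously on $k$.\qed

\section{The main result}

We now show that every real algebraic set is a deformation space, and that its integer points single out the immersions that are globally defined.

\begin{theorem}\label{main}
Let $X\subset\R^s$ be a real algebraic set. There is an integer $p_0$, depending only on $s$ and on a bound for the degrees of the equations of $X$, such that the following holds for all $p\ge p_0$ and $n\ge4p$.
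\begin{itemize}
\item[(a)] The manifold $M^n=\Sf^{n-2s}\times\Tor^{2s}$ carries a real analytic metric such that:
\begin{itemize}
\item[(i)] no open subset of $M^n$ admits an isometric immersion into $\R^{n+p-1}$;
\item[(ii)] $\D_p(U)$ is homeomorphic to $X$ for every simply connected open subset $U\subset M^n$;
\item[(iii)] $\D_p(M)$ is homeomorphic to $X\cap\Z^s$.
\end{itemize}
\item[(b)] The sphere $\Sf^n$ carries real analytic metrics, arbitrarily $C^\infty$-close to the round one, that satisfy (i) and for which $\D_p(U)$ is homeomorphic to $X$ for every connected open subset $U$, including $U=\Sf^n$. If $X$ is compact, the metrics can be chosen so that all their isometric immersions into $\R^{n+p}$ are embeddings.
\end{itemize}
\end{theorem}

In view of Proposition \ref{class}, what remains is an algebraic statement about the sets $K(P)$.

\begin{proposition}\label{alg}
Let $X\subset\R^s$ be the zero set of a polynomial $Q$ of degree at most $\delta$. There is $p_0=p_0(s,\delta)\geq2s$ with the following property. For every $p\ge p_0$ there are an integer $m$ with $p<m<2p$, an admissible $m\times m$ matrix $P$, and a homeomorphism $k\colon X\to K(P)$ such that
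\begin{equation}\label{freq}
k_a(x)=x_a^2+1,\qquad k_{s+a}(x)=x_a^2+x_a+1,\qquad 1\le a\le s.
\end{equation}
\end{proposition}

\proof We rewrite the equation of $X$ in three steps, and then define $P$.

\vspace{1ex}\noindent\emph{Step 1.} For $x\in\R^s$ and $1\le a\le s$ put
$$
t_a=\frac1{1+x_a^2},\qquad t_a'=x_at_a.
$$
For $1\le i\le2s$ put $y_i=(k_i(x)^2-1/4)^{-1}$, with $k_i(x)$ as in (\ref{freq}). All these functions take values in $[-4,4]$. The map $x\mapsto(y,t,t')$ is a homeomorphism of $X$ onto the set of solutions with $y_1,\ldots,y_{2s}>0$ of the polynomial system
$$
t_a^2+t_a'^2=t_a,\qquad y_a(1-t_a^2/4)=t_a^2,\qquad y_{s+a}\big((1+t_a')^2-t_a^2/4\big)=t_a^2,
$$
$$
(t_1\cdots t_s)^\delta\,Q(t_1'/t_1,\ldots,t_s'/t_s)=0.
$$
Indeed, $y_a>0$ forces $t_a\ne0$, and the inverse map is $x_a=t_a'/t_a$.

Introduce a new unknown for each monomial of degree at most $s\delta+3$. Introduce further unknowns for the sums and squares needed to express products by means of $2uv=(u+v)^2-u^2-v^2$. We obtain an equivalent system in unknowns $u_i$, where $u_i=y_i$ for $i\le2s$, in which every equation is either affine or of the form $u_i=u_j^2$. The number of unknowns and of equations of each kind depends only on $s$ and $\delta$. All the $u_i$ are polynomials in $(y,t,t')$. Hence there is a constant $C$ with $|u_i|<C$ on the solutions that correspond to $X$.

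\vspace{1ex}\noindent\emph{Step 2.} Consider symmetric block diagonal matrices with blocks of order one or two. Call such a matrix \emph{special} if it is positive definite and the inverse of each block of order two has off-diagonal entry $-1$. For a block
$$
\left[\begin{array}{cc}\lambda&\tau\\ \tau&\lambda'\end{array}\right]
$$
these conditions mean that $\lambda>0$, $\tau>0$ and $\lambda\lambda'=\tau^2+\tau$.

Form a matrix $Z'$ with a block of order one for each unknown and a block of order two for each equation $u_i=u_j^2$. The blocks of order one are $u_1,\ldots,u_{2s}$, which we place first, and $u_i+C$ for $i>2s$. If $Z'$ is special, the equation $u_i=u_j^2$ can be replaced by the three affine equations
$$
\lambda'=1,\qquad\tau=u_j+C,\qquad\lambda=u_i+(2C+1)u_j+C^2+C
$$
for the entries of its block. Therefore $X$ is homeomorphic to the bounded set of special matrices $Z'$ that satisfy a certain number $J$ of affine equations. Each of these equations involves at most one of the entries $\lambda,\tau,\lambda'$ of each block. So they can be written as
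\begin{equation}\label{wanted}
\<Z'b_{2j-1},b_{2j}\>=c_{2j-1,2j},\qquad1\le j\le J,
\end{equation}
for suitable vectors $b_1,\ldots,b_{2J}$ and constants $c_{2j-1,2j}$.

\vspace{1ex}\noindent\emph{Step 3.} Fix $h\ge2J$. Put $b_0=(1,\ldots,1)$, and $b_\nu=0$ for $2J<\nu\le h$. Let $\mathcal I$ consist of the pairs $(0,\nu)$ with $0\le\nu\le h$, together with the pairs $(\mu,\nu)$ with $1\le\mu<\nu\le2J$ that are not of the form $(2j-1,2j)$.

For each $(\mu,\nu)\in\mathcal I$ append to $Z'$ a new block $\sigma_{\mu\nu}$ of order one. At the same time append a coordinate to each $b_\kappa$, equal to $1$ if $\kappa\in\{0,\mu,\nu\}$ and to $0$ otherwise. Call the enlarged matrix $Z$ and its order $p$. We still have $b_0=(1,\ldots,1)$, and $h<p$. Raising $h$ by one raises $p$ by one. Hence every $p\geq p_0$ is attained, where $p_0$ is the value for $h=2J$.

We choose the remaining constants in the system
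\begin{equation}\label{full}
\<Zb_\mu,b_\nu\>=c_{\mu\nu}\qquad\mbox{for }0\le\mu<\nu\le h\mbox{ and for }\mu=\nu=0
\end{equation}
as follows. The equations with $(\mu,\nu)=(2j-1,2j)$ are exactly (\ref{wanted}). If $\mu\ge1$ and $\nu>2J$, the left-hand side vanishes identically, and we set $c_{\mu\nu}=0$.

The other equations are indexed by $\mathcal I$. They determine first the $\sigma_{\mu\nu}$ with $\mu\ge1$, then the $\sigma_{0\nu}$ with $\nu\geq1$, and finally $\sigma_{00}$. Each of these unknowns equals $c_{\mu\nu}$ minus a linear function of $Z'$ and of the unknowns already determined. Taking the constants positive and large enough, in this order, we make all the $\sigma_{\mu\nu}$ positive on the bounded set of Step 2. Then $X$ is homeomorphic to the set $\mathcal Z$ of special matrices $Z$, with the given block structure, that satisfy (\ref{full}).

\vspace{1ex}\noindent\emph{Step 4.} Set $m=p+h$ and $c=c_{00}$, and let $b_\mu^i$ be the coordinates of $b_\mu$. For distinct $i,j\le p$ put $P_{ij}=1+1/c$ if $i$ and $j$ belong to the same block, and $P_{ij}=1/c$ otherwise. For $i\le p$ and $1\le\mu<\nu\le h$ put
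$$
P_{i,p+\mu}=\frac{c_{0\mu}}c-b_\mu^i,\qquad P_{p+\mu,p+\nu}=\frac{c_{0\mu}c_{0\nu}}c-c_{\mu\nu},
$$
and extend by symmetry. For $i\le2s$ let $P_{ii}=1/c+1/4$. The upper left corner of order $2s$ of $P$ is then positive definite. Hence $P$ is admissible for any sufficiently large choice of its other diagonal entries.

Let $k\in K(P)$, and let $v_1,\ldots,v_m$ satisfy (\ref{gram}). In $\R^p=\R^{p-1}\oplus\R$ consider the vectors
$$
\bar v_i=(v_i,1/\sqrt c)\quad(i\le p),\qquad
\bar u_0=(0,\sqrt c),\qquad \bar u_\mu=(v_{p+\mu},c_{0\mu}/\sqrt c)\quad(\mu\geq1).
$$
By Proposition \ref{obtuse} the $\bar v_i$ form a basis. For $i\ne j$, the product $\<\bar v_i,\bar v_j\>$ is $-1$ if $i$ and $j$ belong to the same block, and $0$ otherwise. So the Gram matrix of this basis is $Z^{-1}$ for a special matrix $Z$. The definition of $P$ also gives $\<\bar u_\mu,\bar v_i\>=b_\mu^i$, and $\<\bar u_\mu,\bar u_\nu\>=c_{\mu\nu}$ for the indices in (\ref{full}). The first of these identities implies that $\<\bar u_\mu,\bar u_\nu\>=\<Zb_\mu,b_\nu\>$. Hence $Z\in\mathcal Z$.

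Conversely, given $Z\in\mathcal Z$, take a basis $\bar v_1,\ldots,\bar v_p$ of $\R^p$ with Gram matrix $Z^{-1}$. Define $\bar u_0,\ldots,\bar u_h$ by $\<\bar u_\mu,\bar v_i\>=b_\mu^i$. By (\ref{full}), the orthogonal projections of $\bar v_1,\ldots,\bar v_p,\bar u_1,\ldots,\bar u_h$ onto the hyperplane $\bar u_0^\perp$ satisfy (\ref{gram}) with
\begin{equation}\label{kform}
k_i^2=P_{ii}-\frac1c+(Z^{-1})_{ii},\qquad
k_{p+\mu}^2=P_{p+\mu,p+\mu}-\frac{c_{0\mu}^2}c+\<Zb_\mu,b_\mu\>.
\end{equation}
These two constructions are continuous and inverse to each other. For $i\le2s$, formula (\ref{kform}) reads $k_i^2=1/4+1/y_i$, which is (\ref{freq}).\qed

\noindent{\it Proof of Theorem \ref{main}.} Taking the sum of the squares of its equations, write $X$ as the zero set of a single polynomial. Let $m$ and $P$ be given by Proposition \ref{alg}, and set $d=n+1-m$. Then $d\ge2p+2\ge\max\{m,p+3\}$, so the construction of the previous section applies.

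For (a), take $l=2s$. A simply connected open subset of $M^n$ lifts isometrically to $\tilde M^n$. Thus (i) and (ii) follow from Propositions \ref{class} and \ref{alg}. The isometric immersions of $M^n$ are those of $\tilde M^n$ that are $2\pi$-periodic in $\theta_1,\ldots,\theta_{2s}$. By Proposition \ref{class}, they are the immersions congruent to some $f_{k(x)}$ for which $k_1(x),\ldots,k_{2s}(x)$ are integers. By (\ref{freq}), this happens precisely when $x\in\Z^s$. This proves (iii).

For (b), take $l=0$, so that $M^n=\tilde M^n$ is a sphere, and apply the same two propositions. Rescaling the metric does not change the deformation spaces. In the coordinates $z/\rho$ and $2\sin(\theta_i/2)/\rho$, the hypersurface (\ref{hyp}) is the unit sphere. In these coordinates $\rho^{-2}g$ converges smoothly to the Euclidean metric as $\rho\to0$. If $X$ is compact, then $K(P)$ is bounded. For small $\rho$ we then have $k_i|\theta_i|<\pi$ on $M^n$ for all $i$ and all $k\in K(P)$, and hence every $f_k$ is injective on $M^n$.\qed

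By the Nash--Tognoli theorem, every closed manifold is diffeomorphic to a real algebraic set. It is therefore the deformation space of a nearly round analytic sphere. Taking $X$ finite, we obtain nearly round analytic spheres with any prescribed number of noncongruent isometric embeddings in their least possible codimension.

\section{Algebraic submanifolds}

We say that a compact Riemannian manifold is \emph{algebraic} if it is a smooth submanifold of a Euclidean space defined by polynomial equations, and its metric is the restriction of a quadratic differential form with polynomial coefficients. All the polynomials here are required to have real algebraic numbers as coefficients, and so are the components of a \emph{polynomial embedding}. These objects are given by finite data, so they can serve as the input of an algorithm.

We use the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{ma} in the following form. There is a polynomial $H(t,x_1,\ldots,x_r)$ with integer coefficients for which no algorithm decides, given $t\in\mathbb N$, whether $H(t,\cdot)$ has a zero in $\Z^r$.

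\begin{corollary}\label{undec}
There are integers $l$ and $p_0$ such that, for each fixed $p\ge p_0$ and $n\ge4p$, neither of the following problems can be solved by an algorithm.
\begin{itemize}
\item[(i)] Given an algebraic Riemannian manifold diffeomorphic to $\Sf^{n-l}\times\Tor^l$, decide whether it admits an isometric immersion into $\R^{n+p}$.
\item[(ii)] Given a polynomial isometric embedding of such a manifold into $\R^{n+p}$, decide whether it is rigid.
\end{itemize}
\end{corollary}

\proof In the variables $z,\cos\theta_i,\sin\theta_i$, both the equation (\ref{hyp}) and the metric $g$ are polynomial. If $Q$ has integer coefficients, all the choices in the proof of Proposition \ref{alg} can be made rational and effective. Indeed, they only require upper bounds for polynomials on a cube, and diagonal entries large enough for $P$ to be positive definite. The vectors $e_i$ are then computed from $P$ by extracting square roots. Hence the manifold in part (a) of Theorem \ref{main} is algebraic and can be computed from $Q$.

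Set $s=r+1$ and $l=2s$. For $x\in\R^s$ consider
$$
Q_t(x)=H(t,x_1,\ldots,x_r),\qquad Q_t'(x)=\|x\|^2\big((x_s-1)^2+Q_t(x)^2\big).
$$
The degrees of these polynomials are bounded independently of $t$, so a single $p_0$ serves for all of them. The manifold associated to $Q_t$ admits an isometric immersion into $\R^{n+p}$ if and only if $H(t,\cdot)$ has an integer zero. This proves (i).

The polynomial $Q_t'$ vanishes at $x=0$, and $k_i(0)=1$ for $i\le l$. By (\ref{kform}), the numbers $k_i(0)^2-P_{ii}$ are rational and do not depend on the diagonal of $P$. So we can choose the large entries $P_{ii}$, $i>l$, in such a way that all the $k_i(0)$ are integers. Then $f_{k(0)}$ is polynomial in $z,\cos\theta_i,\sin\theta_i$, with computable algebraic coefficients.

Take $\rho$ so small that $k_i(0)|\theta_i|<\pi$ on $M^n$ for $i>l$. Then $f_{k(0)}$ is an embedding of $M^n$. By Theorem \ref{main}, it is rigid if and only if $0$ is the only integer zero of $Q_t'$. This holds if and only if $H(t,\cdot)$ has no integer zero, which proves (ii).\qed

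By part (i), the least dimension of a Euclidean space into which an algebraic Riemannian manifold can be isometrically immersed is not computable.

Part (ii) implies that, if ZFC is consistent, one of the embeddings just constructed is rigid although ZFC does not prove it. Otherwise we could search simultaneously for an integer zero of $H(t,\cdot)$ and for a proof of rigidity, and this would solve an undecidable problem.

\section{Codimension two}

In Theorem \ref{main} the codimension grows with the complexity of $X$. Here we show that, for compact $C^\infty$ submanifolds, it can be kept equal to two at the price of finitely many extra copies. The deformations below are of a simpler nature than those above, since they are local congruences away from a hypersurface. By Sacksteder's theorem, nothing similar occurs in codimension one.

We need two known results. The first is the rigidity theorem of do Carmo and Dajczer \cite{cd} in codimension two. It states that $f\colon M^n\to\R^{n+2}$ is rigid if, at every point, the index of relative nullity is at most $n-5$ and the shape operator in every nonzero normal direction has rank at least three.

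The second is due to Kapovich and Millson \cite{km}. A \emph{planar linkage} is a finite connected graph whose edges, called bars, have prescribed positive lengths. Its \emph{moduli space} is the space of its realizations in $\R^2$ modulo orientation preserving motions. They proved that for every closed manifold $Y$ there is a planar linkage whose moduli space is homeomorphic to a disjoint union of finitely many copies of $Y$.

\begin{theorem}\label{two}
Given $n\ge5$ and a closed manifold $Y$, there is a compact Riemannian manifold $M^n$ such that $\D_2(M)$ is homeomorphic to a nonempty disjoint union of finitely many copies of $Y$.
\end{theorem}

\proof We may assume that $\dim Y>0$, since a point is covered by the rigidity theorem and the transversality argument below. Take a linkage for $Y$ as above, and fix a realization of it with vertices $x_j\in\R^2$. Consider the $n$-planes $\Pi_j=\{x_j\}\times\R^n\subset\R^{n+2}$.

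For each pair of bars with a common vertex $j$, choose a round $n$-disc $D\subset\Pi_j$. Choose also an embedded $n$-sphere $\Sigma\subset\R^{n+2}$ that contains a neighborhood of $D$ in $\Pi_j$. Assign $D$ to one bar of the pair and the closure of $\Sigma\setminus D$ to the other. Then join the pieces assigned to each bar by thin immersed tubes attached in their interiors. This yields an immersion $f_0$ of a closed manifold $M^n$. The union $S$ of the spheres $\partial D$ cuts $M^n$ into connected pieces $B_b$, one for each bar $b$.

In the space of pairs of symmetric matrices of order $n$, those with a common kernel of dimension at least $n-4$ have codimension $n^2-3n-4\ge6$. Those having a nontrivial linear combination of rank at most two have codimension at least $\binom{n-1}2-1\ge5$.

Apply Thom's transversality theorem on $M^n\setminus S$, using perturbations in the Fr\'echet space of maps that vanish to infinite order along $S$. We obtain an immersion $f$ that agrees with $f_0$ to infinite order along $S$. On $M^n\setminus S$ it satisfies the hypotheses of the rigidity theorem outside a closed finite union of submanifolds of codimension at least five. Such a set does not disconnect the interior of any $B_b$. We give $M^n$ the metric induced by $f$.

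It follows that any isometric immersion $\hat f\colon M^n\to\R^{n+2}$ is equal to $\tau_b\circ f$ on $B_b$, for a rigid motion $\tau_b$. As $f(B_b)$ lies in no hyperplane, $\tau_b$ is unique and depends continuously on $\hat f$. Comparing first derivatives along $S$, we find that
\begin{equation}\label{hinge}
\tau_b=\tau_{b'}\mbox{ on }\Pi_j\mbox{ whenever the bars } b \mbox{ and } b' \mbox{ share the vertex } j.
\end{equation}
Conversely, any family of rigid motions satisfying (\ref{hinge}) defines a smooth isometric immersion. This is because, along each $\partial D$, the map $f$ agrees to infinite order with a map into the corresponding plane $\Pi_j$.

Normalize $\hat f$ by requiring $\tau_{b_0}$ to be the identity for one bar $b_0$. A rigid motion that fixes $\Pi_j$ pointwise is the product of an isometry of $\R^2$ with the identity of $\R^n$. By (\ref{hinge}) and the connectedness of the linkage, all the $\tau_b$ have this form. A family of isometries of $\R^2$ satisfying (\ref{hinge}) amounts to a realization of the linkage in which $b_0$ stays in place, together with a choice of orientation for each other bar. Therefore $\D_2(M)$ is homeomorphic to the product of the moduli space of the linkage with a finite set.\qed

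\end{document}
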